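\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[BCOV invariants and mirror Chern classes]{BCOV invariants of toric degenerations\\ and Chern classes of their mirrors}
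\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Genus one mirror symmetry predicts that the BCOV invariant vanishes, at a large complex structure limit of Calabi--Yau $n$-folds, to an order given by the number $c_{n-1}\cdot H$ of the mirror. We prove this for all Gross--Siebert mirror pairs, in every dimension and allowing the mirror to be singular. The formula is one coefficient of an identity between the topological zeta function of the degeneration and the total stringy Chern class of the mirror. We also find the order of vanishing for quasi-homogeneous smoothings of isolated canonical singularities. Finally, we prove a Koecher principle, which reduces the sign of this order to the boundary divisors of the Baily--Borel compactification.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The BCOV invariant $\tau_{BCOV}$ of a Calabi--Yau manifold is a normalized product of holomorphic analytic torsions. It goes back to Bershadsky--Cecotti--Ooguri--Vafa \cite{BCOV}, and was constructed by Fang--Lu--Yoshikawa \cite{FLY} for threefolds and by Eriksson--Freixas i Montplet--Mourougane \cite{EFM} in general. On a moduli space, it is governed by the holomorphic anomaly equation and by its boundary behaviour. This article determines the boundary behaviour for a large class of degenerations, and shows that it agrees with mirror symmetry.

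\subsection{The BCOV invariant at a large complex structure limit}
For a projective degeneration $f\colon X\to\D$ of Calabi--Yau $n$-folds, there is a rational number $\kappa_f$ such that
\[
\log\tau_{BCOV}(X_t)=\kappa_f\log|t|^2+O(\log\log|t|^{-1}).
\]
We call it the \emph{BCOV exponent}. Suppose that $f$ is a large complex structure limit, mirror to a polarized Calabi--Yau variety $(Y_\infty,H)$. The prediction recorded in \cite[(1.4)]{EFM} is
\begin{equation}\label{eq:prediction}
\kappa_f=\frac{(-1)^{n+1}}{12}\int_{Y_\infty}c_{n-1}(Y_\infty)\,H .
\end{equation}
This is the part of the genus one BCOV conjecture which corresponds to constant maps. It is known for the mirror quintic \cite{FLY}, for abelian and hyperk\"ahler varieties \cite{EFM}, and for the mirrors of hypersurfaces in projective space \cite{EFM2}.

The construction of Gross and Siebert \cite{GS1,GS2,GS3} attaches two mirror toric degenerations to a polarized integral affine manifold with simple singularities. It extends the Batyrev--Borisov construction \cite{Gross} and requires no ambient toric variety. From dimension four on, the mirror of a manifold may be singular. We then read \eqref{eq:prediction} with the stringy Chern class $c^{\st}$, which is the usual Chern class in the smooth case.

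\begin{thmintro}\label{thmA}
Let $f\colon X\to\D$ and $(Y\to\D,H)$ be a Gross--Siebert mirror pair of relative dimension $n$, or more generally a dual pair in the sense of Definition \ref{def:dual}. If the general fiber of $f$ is smooth, then
\[
\kappa_f=\frac{(-1)^{n+1}}{12}\int_{Y_\infty}c^{\st}_{n-1}(Y_\infty)\,H .
\]
\end{thmintro}

\subsection{Zeta functions and mirror symmetry}
Let $Z_f(s)$ be the topological zeta function of the degeneration, in the sense of Denef--Loeser \cite{DL}. Its definition is recalled in \S\ref{subsec:zeta}. After a suitable base change, its expansion at infinity starts with
\[
Z_f(s)=\frac{\chi(X_\infty)}{s}+\frac{12\kappa_f}{s^2}+\cdots .
\]
Theorem \ref{thmA} follows from a mirror interpretation of the whole expansion.

\begin{thmintro}\label{thmB}
For every dual pair, with possibly singular general fibers on both sides,
\[
Z_f(s)=(-1)^n\int_{Y_\infty}\frac{c^{\st}(Y_\infty)}{s+H}.
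\]
\end{thmintro}

Thus the degeneration knows all the numbers $c^{\st}_{n-j}\cdot H^j$ of the mirror. The first coefficient gives the mirror symmetry of stringy Euler numbers, for which see \cite{BB,GS2}. The last one identifies the volume of the affine manifold with the degree of the mirror. The proof matches the two sides stratum by stratum, much as dual faces are matched in \cite{BB}.

The use of motivic integration in the study of the BCOV invariant is due to Fu--Zhang \cite{FZ}, who proved its birational invariance. Nicaise--Overholser--Ruddat \cite{NOR} computed the motivic zeta functions of the quartic degeneration and of its Gross--Siebert mirror. Theorem \ref{thmB} can also be seen as an analogue of the Gamma conjecture \cite{AGIS}, in which period integrals are replaced by Euler characteristics.

\subsection{Quasi-homogeneous singularities}
The zeta function also computes the exponent at finite distance. Vafa \cite{Vafa} interpreted the exponent at a conifold point as a count of massless states. The next statement gives such a count in geometric terms.

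\begin{thmintro}\label{thmC}
Let $f\colon X\to\D$ be a degeneration of Calabi--Yau manifolds of dimension $n\geq2$, such that $X_0$ has isolated canonical Gorenstein singularities. Suppose that at each singular point $p$ the germ $(X,p)$ has a $\C^\times$-action with positive weights, for which $t$ has weight $d_p$ and a generator of $K_{X/\D}$ has weight $w_p$. Then
\[
\kappa_f=\frac1{12}\sum_p\frac{w_p}{d_p}\bigl(e_{\st}(X_0;p)-\chi(M_p)\bigr),
\]
where $e_{\st}(X_0;p)$ is the local stringy Euler number and $M_p$ is the Milnor fiber.
\end{thmintro}

Ordinary double points were treated in \cite{FLY,EFM}. For a smooth total space, Eriksson--Freixas i Montplet \cite{EF} relate the exponent to the spectrum of the singularities. In Theorem \ref{thmC} the total space may be singular, and the singularities need not be complete intersections.

\subsection{Relations with the sign problem}
It is conjectured in \cite{EFM} that $\kappa_f\geq0$ for all maximally unipotent degenerations of threefolds, and the sign for other degenerations is raised there as a question. We do not settle this conjecture. We prove it for toric degenerations as above (Corollary \ref{cor:three}). In general, we reduce the question for a given family to finitely many degenerations.

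Consider a smooth projective family of Calabi--Yau manifolds over a smooth quasi-projective variety $S$, with generically injective Kodaira--Spencer map. Let $\overline S$ be a smooth projective compactification whose boundary $\sum D_i$ has simple normal crossings. After passing to a finite cover, we may assume that the local monodromies are unipotent. By Bakker--Filipazzi--Mauri--Tsimerman \cite{BFMT}, the Griffiths bundle defines a contraction $\gamma\colon\overline S\to S^{BB}$ onto a normal projective variety, the Baily--Borel model. Write $\kappa_i$ for the BCOV exponent along a general curve transversal to $D_i$.

\begin{thmintro}\label{thmD}
The following are equivalent.
\begin{enumerate}
\item The BCOV exponent is non-negative along every arc $\D\to\overline S$ which maps $\D^\times$ to $S$.
\item We have $\kappa_i\geq0$ for every $D_i$ which is not contracted by $\gamma$.
\end{enumerate}
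\end{thmintro}

\subsection{Notations and conventions}
A \emph{degeneration} is a flat projective morphism $f\colon X\to\D$ from a normal complex space to a disc with coordinate $t$, with connected fibers of dimension $n$. We shrink $\D$ freely. The special fiber is $X_0$ and a general fiber is $X_\infty$. Whenever $\kappa_f$ is considered, the fibers over $\D^\times$ are smooth with trivial canonical bundle and, as in \cite{EFM}, $f$ is the germ of an algebraic family. The same applies to the arcs in Theorem \ref{thmD}.

A degeneration is \emph{crepant} if $K_X$ is trivial, $X_0$ is reduced, $(X,X_0)$ is log canonical and $X\setminus X_0$ has canonical singularities.

For a simple normal crossings divisor $\sum E_i$, we put $E_I=\bigcap_{i\in I}E_i$ and $E_I^\circ=E_I\setminus\bigcup_{j\notin I}E_j$. We write $c_*$ for MacPherson's Chern class of a constructible function $\phi$. On a compact variety its degree is the Euler integral $\int\phi\,d\chi$.

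For a full-dimensional lattice polytope $P$, the associated projective toric variety is $\PP_P$, and its polarization is $h_P$. A lattice polytope $\Delta$ is \emph{subordinate} to $P$ if the normal fan of $P$ refines that of $\Delta$. It then defines a nef class on $\PP_P$.

\section{Zeta functions of degenerations}

In this section we recall the stringy invariants that we need, and we locate the BCOV exponent in the expansion of the zeta function.

\subsection{Stringy Euler numbers}\label{subsec:zeta}
Let $(V,B)$ be a Kawamata log terminal pair, where $B$ need not be effective. Choose a log resolution $\pi$. Let $E_i$ be the exceptional divisors and the strict transforms of the components of $B$, with log discrepancies $A_i>0$. For $x\in V$, put
\[
e_{\st}(V,B;x)=\sum_I\chi\bigl(E_I^\circ\cap\pi^{-1}(x)\bigr)\prod_{i\in I}\frac1{A_i}.
\]
This number is independent of $\pi$ and depends only on the analytic germ at $x$ \cite{Bat,DL,dFLNU}. For $B=0$ we omit $B$. The \emph{stringy Chern class} of \cite{Aluffi,dFLNU} is
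\[
c^{\st}(V)=c_*\bigl(e_{\st}(V;\cdot)\bigr).
\]
If $V$ has a crepant resolution, this is the direct image of the Chern class of the resolution.

Suppose that $V$ is the affine toric variety of a full-dimensional cone $C$, that $x$ is its fixed point, and that $B$ is toric. Log discrepancies are then given by a linear form $A$ on $C$. In a toric resolution only the fixed points contribute. Each of them contributes the integral of $e^{-A}$ over a unimodular cone. Hence
\begin{equation}\label{eq:toric}
e_{\st}(V,B;x)=\int_Ce^{-A},
\end{equation}
for the Lebesgue measure normalized by the lattice.

\begin{definition}
Let $f\colon X\to\D$ be a crepant degeneration. For $x\in X_0$ and rational $s>0$, we put
\[
Z_x(s)=e_{\st}\bigl(X,(1-s)X_0;x\bigr),\qquad Z_f(s)=\int_{X_0}Z_x(s)\,d\chi .
\]
\end{definition}

These are rational functions of $s$. Indeed $A_i=a_i+sN_i$, where $a_i$ is the log discrepancy of $E_i$ for $(X,X_0)$ and $N_i=\ord_{E_i}t$.

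\subsection{The BCOV exponent}
A \emph{semi-stable resolution} of $X$ is a projective resolution $\pi\colon W\to X$, which is an isomorphism over $\D^\times$, and for which $W_0=\sum E_i$ is reduced with simple normal crossings. If the fibers over $\D^\times$ are smooth, one exists after a base change $t\mapsto t^k$.

\begin{proposition}\label{prop:kappa}
Let $f$ be a crepant degeneration of Calabi--Yau manifolds which has a semi-stable resolution. Then, as $s\to\infty$,
\[
Z_f(s)=\frac{\chi(X_\infty)}s+\frac{12\kappa_f}{s^2}+O(s^{-3}).
\]
Moreover, $sZ_x(s)$ tends to the Euler characteristic of the Milnor fiber at $x$.
\end{proposition}

\begin{proof}
All the $N_i$ are equal to $1$, so that
\[
Z_x(s)=\sum_{I\neq\emptyset}\chi\bigl(E_I^\circ\cap\pi^{-1}(x)\bigr)\prod_{i\in I}\frac1{s+a_i}.
\]
The claims about the coefficient of $s^{-1}$ are A'Campo's formula. It remains to show that
\begin{equation}\label{eq:kappa}
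12\kappa_f=\delta-\sum_ia_i\chi(E_i^\circ),\qquad\text{where }\delta=\sum_{|I|=2}\chi(E_I^\circ).
\end{equation}

Put $B=\sum a_iE_i$. It is a canonical divisor of $W$, and $\min a_i=0$. Hence $B$ is the divisor of a generator of the direct image of $K_{W/\D}$. Put also $\chi_k=\sum_{|I|=k}\chi(E_I)$. The monodromy is unipotent, so \cite[Thm.~6.5]{EFM} states that
\begin{align*}
12\kappa_f={}&(3n+1)\bigl(\chi(W_\infty)-\chi(W_0)\bigr)+\sum_{k=1}^{n+1}(-1)^k\frac{(k-1)(3k+6n+2)}2\chi_k\\
&-(-1)^n\Bigl(\int_Bc_n(\Omega_W)+\sum_{1\leq|I|\leq n}\int_{E_I}c_1(\Omega_{E_I})\,c_{n-|I|}(\Omega_{E_I})\Bigr).
\end{align*}
By inclusion and exclusion,
\[
\chi(W_\infty)-\chi(W_0)=\sum_k(-1)^{k+1}(k-1)\chi_k,\qquad\delta=\sum_k(-1)^k\binom k2\chi_k .
\]
The first line is therefore equal to $3\delta$.

In the second line we use adjunction, $c_1(\Omega_{E_I})=B-\partial_I$ with $\partial_I=\sum_{j\notin I}E_j|_{E_I}$. We treat the terms containing $\partial_I$ by the recursion of \cite[Prop.~7.1]{EFM}. Put
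\[
J_k=-\sum_{|I|=k}\int_{E_I}\partial_I\,c_{n-k}(\Omega_{E_I}),\qquad J_{n+1}=0 .
\]
On $E_{I\cup\{j\}}$ we have $c(\Omega_{E_I})=(1-E_j)\,c(\Omega_{E_{I\cup\{j\}}})$. On each $E_K$ we have $\sum_{j\in K}E_j=-\partial_K$. Hence
\[
J_k=(-1)^{n-k+1}(k+1)\chi_{k+1}+J_{k+1},
\]
and $\sum_kJ_k=(-1)^n2\delta$. These terms contribute $-2\delta$.

For the terms containing $B$, the residue sequence gives
\[
c(\Omega_W(\log W_0))=c(\Omega_W)\prod_i\Bigl(1+\frac{E_i}{1-E_i}\Bigr)=\sum_Ic(\Omega_{E_I})\cap[E_I],
\]
with $E_\emptyset=W$. They thus contribute $-(-1)^n\int_Bc_n(\Omega_W(\log W_0))$. By the logarithmic Gauss--Bonnet formula, this is $-\sum a_i\chi(E_i^\circ)$. Adding the three contributions proves \eqref{eq:kappa}.
\end{proof}

\section{Toric degenerations and their mirrors}

In this section we prove Theorems \ref{thmA} and \ref{thmB}. Each stratum of a toric degeneration carries two families of polytopes. One describes the transversal singularities, and the other the locus where these occur. Mirror symmetry exchanges the two families, and we show that they enter our formulas in the same way up to sign.

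\subsection{Local models}
Let $P\subset M_\R$ be a full-dimensional lattice polytope, and let $(\Delta_i)_{i\in J}$ be lattice polytopes subordinate to $P$. Consider the Cayley cone
\[
C=\Bigl\{(m,b_0,(b_i))\ :\ b_0,b_i\geq0,\ \ m\in b_0P+\sum_{i\in J}b_i\Delta_i\Bigr\},
\]
with the lattice $M\oplus\Z\oplus\Z^J$. Let $U(P;\Delta_J)$ be the affine toric variety whose fan consists of the faces of $C$. The linear form $b_0$ defines a function $t$ on it. For instance, $P=[0,k]$ and $\Delta_1=[0,1]$ give the equation $xy=t^kz$.

The primitive generators of $C$ lie on the hyperplane $b_0+\sum b_i=1$. Hence $U(P;\Delta_J)$ is Gorenstein and canonical, and its special fiber is reduced. Its base change under $t\mapsto t^k$ is $U(kP;\Delta_J)$.

We say that a degeneration has \emph{type $(P;\Delta_J)$} at $x\in X_0$ if its germ at $x$ is isomorphic over $\D$ to the product of a smooth germ with the germ of $U(P;\Delta_J)$ at the fixed point.

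For a constructible function $\phi$ on $X$, we write $\psi\phi$ for its specialization to $X_0$. The value of $\psi\phi$ at $x$ is the Euler integral of $\phi$ over the Milnor fiber at $x$.

\begin{lemma}\label{lem:local}
Suppose that $X$ has type $(P;\Delta_J)$ at $x$, and let $z_i$ be the class of $\Delta_i$ on $\PP_P$. Then
\[
Z_x(s)=\int_{\PP_P}\frac1{s-h_P}\prod_{i\in J}\frac1{1-z_i},
\qquad
\bigl(\psi\,e_{\st}(X;\cdot)\bigr)(x)=\int_{\PP_P}\prod_{i\in J}\frac1{1-z_i}.
\]
\end{lemma}

\begin{proof}
A smooth factor changes neither quantity, so we may assume that $X=U(P;\Delta_J)$. The log discrepancy of $(X,(1-s)X_0)$ is $s$ on the components of $X_0$ and $1$ on the other toric divisors. It is thus the linear form $sb_0+\sum b_i$. By \eqref{eq:toric},
\[
Z_x(s)=\int_{b_0,b_i\geq0}\vol\Bigl(b_0P+\sum b_i\Delta_i\Bigr)e^{-sb_0-\sum b_i}\,db .
\]
The volume is equal to $\int_{\PP_P}\exp(b_0h_P+\sum b_iz_i)$. Integration in $b$ gives the first formula.

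For the second one, choose a toric log resolution. Specialization commutes with proper direct images, and only torus fixed points contribute to the Euler integral over the fiber of $x$. Consider the fixed point of a maximal cone of the resolution. If at least two of its rays have $b_0>0$, all the strata of the local Milnor fiber have Euler characteristic zero. If exactly one ray has $b_0>0$, then $b_0=1$ on its generator, because the cone is unimodular. The contribution is then $\prod1/a_j$, taken over the other rays.

In both cases, the contribution is the limit as $s\to\infty$ of $s$ times the contribution of the same cone to $Z_x(s)$. The required value is therefore $\lim sZ_x(s)$, and we conclude by the first formula.
\end{proof}

\subsection{Chern classes of the strata}
Let $g_1,\ldots,g_r$ be Laurent polynomials on the open torus of $\PP_P$, whose Newton polytopes $\Delta_1,\ldots,\Delta_r$ are subordinate to $P$. We call them \emph{non-degenerate} if, on a toric resolution of $\PP_P$, the closures of their zero loci are smooth and form a normal crossings divisor together with the toric boundary. This is the condition of Khovanskii \cite{Kho}. For a point $x$ of the torus, put
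\[
J(x)=\{i\ :\ g_i(x)=0\}.
\]

\begin{lemma}\label{lem:csm}
Let $u_1,\ldots,u_r$ belong to a commutative $\Q$-algebra. Let $\phi$ be the constructible function on $\PP_P$ which is equal to $\prod_{i\in J(x)}(1+u_i)$ on the torus and to zero elsewhere. If the $g_i$ are non-degenerate, then
\[
c_*(\phi)=\prod_{i=1}^r\Bigl(1+u_i\frac{z_i}{1+z_i}\Bigr)\cap[\PP_P].
\]
\end{lemma}

\begin{proof}
By the functoriality of $c_*$ and the projection formula, we may work on a toric resolution. We have $\phi=\sum_J\bigl(\prod_{i\in J}u_i\bigr)\mathbf 1_{V_J}$, where $V_J$ is the common zero locus in the torus of the $g_i$ with $i\in J$. The closure $\overline V_J$ is a normal crossings compactification of $V_J$. So $c_*(\mathbf 1_{V_J})$ is the Chern class of its logarithmic tangent bundle, capped with $[\overline V_J]$ \cite{Aluffi2}. The logarithmic tangent bundle of the toric variety is trivial. By the normal sequence, $c_*(\mathbf 1_{V_J})=\prod_{i\in J}z_i/(1+z_i)$. The lemma follows by summing over $J$.
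\end{proof}

\subsection{Dual pairs}
We isolate the properties of a mirror pair which are used in the proof. Let $\mathcal P$ be a finite set. For each $\tau\in\mathcal P$, suppose given:
\begin{itemize}
\item two full-dimensional lattice polytopes $P_\tau$ and $\check P_\tau$, in two lattices whose ranks add up to $n$;
\item lattice polytopes $\Delta_{\tau,i}$ subordinate to $P_\tau$ and $\check\Delta_{\tau,i}$ subordinate to $\check P_\tau$, for $1\leq i\leq r(\tau)$.
\end{itemize}

\begin{definition}\label{def:dual}
Let $f\colon X\to\D$ and $Y\to\D$ be crepant degenerations, and let $H$ be a relatively ample class on $Y$. They form a dual pair, with the above data, if the following conditions hold.
\begin{enumerate}
\item The fiber $X_0$ is the disjoint union of locally closed subvarieties $X_\tau^\circ$, each identified with the open torus of $\PP_{\check P_\tau}$. This torus carries non-degenerate Laurent polynomials with Newton polytopes $\check\Delta_{\tau,i}$, and $X$ has type $(P_\tau;\Delta_{\tau,J(x)})$ at each $x\in X_\tau^\circ$.
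\item The fiber $Y_0$ is the disjoint union of locally closed subvarieties $Y_\tau^\circ$, each identified with the open torus of $\PP_{P_\tau}$. This torus carries non-degenerate Laurent polynomials with Newton polytopes $\Delta_{\tau,i}$, and $Y$ has type $(\check P_\tau;\check\Delta_{\tau,J(y)})$ at each $y\in Y_\tau^\circ$.
\item The inclusion of $Y_\tau^\circ$ extends to a morphism $\PP_{P_\tau}\to Y_0$, under which $H$ pulls back to $h_{P_\tau}$.
\end{enumerate}
\end{definition}

\begin{example}[Gross--Siebert mirror pairs]\label{ex:GS}
Let $(B,\mathcal P)$ be a closed oriented integral affine manifold with singularities, with a positive and simple polyhedral decomposition \cite[Def.~1.54 and 1.60]{GS1}. Let $\varphi$ be a polarization. For a cell $\tau$, take $P_\tau=\tau$, let $\check P_\tau$ be the Legendre dual cell, and let $\Delta_{\tau,i}$ and $\check\Delta_{\tau,i}$ be the monodromy polytopes. Let $X$ and $Y$ be projective Gross--Siebert smoothings \cite{GS3} for which $(B,\mathcal P)$ is, respectively, the dual intersection complex and the polarized intersection complex.

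The components of the singular locus of the log structure in $X_\tau^\circ$ have Newton polytopes $\check\Delta_{\tau,i}$. Their Cayley polytope is a simplex. After an isogeny of tori their equations are therefore linear in disjoint sets of variables, so they are non-degenerate. By \cite[Thm.~2.6, Def.~2.7 and \S2.2]{GS2}, the smoothing is a divisorial deformation, which means that it has the local models required in (1). The Legendre transform exchanges the two families of monodromy polytopes, and this gives (2). Condition (3) is the definition of the intersection complex.

The smoothings of \cite{GS3} are formal, and we refer to \cite{RS} for their convergence. When the general fiber is smooth, the local models are determined by a truncation of finite order in $t$ \cite{Elkik}. Any sufficiently close algebraic approximation of $X$ may then be used in Theorem \ref{thmA}.
\end{example}

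Definition \ref{def:dual} does not ask the polytopes to be simplices. It is modelled on the toric log Calabi--Yau spaces of complete intersection type of Ruddat \cite{Ruddat}.

\subsection{The mirror identity}
Fix a dual pair. For $\tau\in\mathcal P$, consider the $n$-dimensional variety
\[
\Pi_\tau=\PP_{P_\tau}\times\PP_{\check P_\tau}.
\]
We write $h$, $z_i$ and $\check z_i$ for the classes on $\Pi_\tau$ defined by $P_\tau$, $\Delta_{\tau,i}$ and $\check\Delta_{\tau,i}$.

\begin{proof}[Proof of Theorem \ref{thmB}]
We first compute the left hand side. By Lemma \ref{lem:local}, for $x\in X_\tau^\circ$ we have
\[
Z_x(s)=\int_{\PP_{P_\tau}}\frac1{s-h}\prod_{i\in J(x)}(1+u_i),\qquad u_i=\frac{z_i}{1-z_i}.
\]
Apply Lemma \ref{lem:csm} on $\PP_{\check P_\tau}$, with coefficients in the even cohomology of $\PP_{P_\tau}$. Taking degrees and summing over $\tau$, we obtain
\begin{equation}\label{eq:Bside}
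Z_f(s)=\sum_\tau\int_{\Pi_\tau}\frac1{s-h}\prod_i\Bigl(1+\frac{z_i\check z_i}{(1-z_i)(1+\check z_i)}\Bigr).
\end{equation}

We turn to the right hand side. Put $\phi=e_{\st}(Y;\cdot)$. For small $t\neq0$, a log resolution of $Y$ restricts to a log resolution of $Y_t$ with the same discrepancies. Hence $\phi|_{Y_t}=e_{\st}(Y_t;\cdot)$. By Verdier's theorem \cite{Verdier}, $c_*$ commutes with specialization. Therefore
\[
\int_{Y_\infty}\frac{c^{\st}(Y_\infty)}{s+H}=\int_{Y_0}\frac{c_*(\psi\phi)}{s+H}.
\]
By Lemma \ref{lem:local}, for $y\in Y_\tau^\circ$ we have
\[
\psi\phi(y)=\int_{\PP_{\check P_\tau}}\prod_{i\in J(y)}(1+\check u_i),\qquad\check u_i=\frac{\check z_i}{1-\check z_i}.
\]
Apply Lemma \ref{lem:csm} on $\PP_{P_\tau}$, and push the result forward to $Y_0$ by the morphism of condition (3). This gives
\begin{equation}\label{eq:Aside}
\int_{Y_\infty}\frac{c^{\st}(Y_\infty)}{s+H}=\sum_\tau\int_{\Pi_\tau}\frac1{s+h}\prod_i\Bigl(1+\frac{z_i\check z_i}{(1+z_i)(1-\check z_i)}\Bigr).
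\end{equation}

The substitution $(h,z_i,\check z_i)\mapsto(-h,-z_i,-\check z_i)$ takes the integrand of \eqref{eq:Aside} to that of \eqref{eq:Bside}. It multiplies the part of degree $n=\dim\Pi_\tau$ by $(-1)^n$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Choose $k\geq1$ such that the base change $f_k$ of $f$ under $t\mapsto t^k$ has a semi-stable resolution. The local models of $f_k$ are obtained by replacing $P_\tau$ with $kP_\tau$. Hence $f_k$ and $(Y,kH)$ form a dual pair. We compare the coefficients of $s^{-2}$ in Proposition \ref{prop:kappa} and Theorem \ref{thmB}, and find
\[
12\kappa_{f_k}=(-1)^{n+1}\int_{Y_\infty}c_{n-1}^{\st}(Y_\infty)\,kH .
\]
Since $\kappa_{f_k}=k\kappa_f$, the theorem follows.
\end{proof}

Formula \eqref{eq:Bside} uses only condition (1) of Definition \ref{def:dual}. It therefore computes the exponent without reference to a mirror.

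\begin{corollary}\label{cor:three}
Let $f$ be a crepant degeneration of Calabi--Yau threefolds which satisfies condition (1) of Definition \ref{def:dual}. Then
\[
12\kappa_f=\sum_{\dim P_\tau=2}\ \sum_i(h\cdot z_i)\deg\check z_i\ \geq\ 0 .
\]
\end{corollary}

\begin{proof}
By the same base change argument, $12\kappa_f$ is the coefficient of $s^{-2}$ in \eqref{eq:Bside}. This coefficient is obtained by integrating $h$ against the part of degree two of the product, which is $\sum_iz_i\check z_i$. All the classes involved are nef.
\end{proof}

For example, consider the family $x_0\cdots x_4=tF$, where $F$ is a general quintic. Each of the ten coordinate lines contains five points with local equation $xyz=tw$. At these points $P_\tau=\Delta_{\tau,1}$ is the standard triangle, so that $12\kappa_f=50$.

\section{Asymptotics for quasi-homogeneous singularities}

In this section we prove Theorem \ref{thmC}. The $\C^\times$-action forces the local zeta function to have at most two poles, both simple. It is then determined by its behaviour at zero and at infinity.

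\begin{proof}[Proof of Theorem \ref{thmC}]
The fiber $X_0$ is irreducible and Gorenstein, so $K_X$ is trivial. By inversion of adjunction, $(X,X_0)$ is purely log terminal. In particular $f$ is crepant.

A base change of degree $k$ preserves the hypotheses. It multiplies $\kappa_f$ and each $\lambda_p=w_p/d_p$ by $k$, and it changes neither $X_0$ nor $M_p$. We may thus assume that $X$ has a semi-stable resolution. At a smooth point of $X_0$ we have $Z_x(s)=1/s$. By Proposition \ref{prop:kappa}, it suffices to find the coefficient of $s^{-2}$ in $Z_p(s)$ for each singular point $p$.

Replace the germ $(X,p)$ by the corresponding affine cone. Then $X^*=X\setminus\{p\}$ is smooth, and $X_0\cap X^*$ is a smooth invariant divisor. The weighted blow-up of $p$ is $(X^*\times\C)/\C^\times$, with exceptional divisor $V=X^*/\C^\times$. Near a point of $V$ it is the quotient of $\C\times\C^n$ by a diagonal action of a finite cyclic group. In this chart $V$ is the first coordinate hyperplane. The strict transform of $X_0$, if it passes through the point, is another coordinate hyperplane.

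The crepant pull-back of $(X,(1-s)X_0)$ to the chart has log discrepancy $w_p+sd_p$ along $V$. It has log discrepancy $s$ along the strict transform of $X_0$, and $1$ along the other coordinate hyperplanes. By \eqref{eq:toric}, the local stringy Euler number at each point of $V$ is a constant multiple of either $1/(s+\lambda_p)$ or $1/(s(s+\lambda_p))$. Integration over $V$ gives
\[
Z_p(s)=\frac{\alpha s+\beta}{s(s+\lambda_p)}
\]
for some constants $\alpha$ and $\beta$.

By Proposition \ref{prop:kappa}, $\alpha=\chi(M_p)$. To find $\beta$, take a log resolution of $(X,X_0)$. All its exceptional divisors have $a_i>0$. Hence only the strata contained in the strict transform of $X_0$ contribute to the residue at $s=0$. By adjunction, the $a_i$ are also the log discrepancies of the induced resolution of $X_0$. The residue is therefore $e_{\st}(X_0;p)$, and $\beta=\lambda_p\,e_{\st}(X_0;p)$. We conclude that
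\[
Z_p(s)=\frac{\chi(M_p)}s+\frac{\lambda_p\bigl(e_{\st}(X_0;p)-\chi(M_p)\bigr)}{s^2}+O(s^{-3}).\qedhere
\]
\end{proof}

\begin{remark}
\begin{enumerate}
\item For $t=z_0^2+\cdots+z_n^2$ we have $\lambda_p=(n-1)/2$ and $e_{\st}(X_0;p)=\chi(Q)/(n-1)$, where $Q\subset\PP^n$ is a smooth quadric. The contribution to $\kappa_f$ is $(n+1)/24$ for odd $n$ and $-(n-2)/24$ for even $n$. This recovers the exponents of \cite[Thm.~7.3]{EFM}.
\item The anticanonical cone over the del Pezzo surface of degree $6$ has $e_{\st}=6$. It is a hyperplane section of the cone over $(\PP^1)^3$, and also of the cone over the flag threefold. In both cases $\lambda_p=1$, while $\chi(M_p)$ is $2$ and $0$ respectively. These two smoothings of the same singularity contribute $1/3$ and $1/2$.
\end{enumerate}
\end{remark}

\section{A Koecher principle for the BCOV invariant}

In this section we prove Theorem \ref{thmD}, and we keep the notation introduced before its statement. We assemble the exponents into a divisor on $\overline S$, and show that it is numerically trivial on the fibers of $\gamma$.

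\subsection{The BCOV divisor}
Let $\mathcal F^{p,k}$ be the canonical extension to $\overline S$ of the $p$-th step of the Hodge filtration on the $k$-th cohomology. With additive notation, define a line bundle and a $\Q$-line bundle by
\[
\mathcal G=\sum_k\sum_{p\geq1}\det\mathcal F^{p,k},\qquad
\mathcal L=\frac\chi{12}\mathcal F^{n,n}-\sum_k(-1)^k\sum_{p\geq1}\det\mathcal F^{p,k}.
\]
Here $\chi$ is the Euler characteristic of a fiber. The bundle $\mathcal G$ is the Griffiths bundle. It is semi-ample by \cite{BFMT}, and $\gamma$ is the associated morphism with connected fibers.

Over $S$ we give $\mathcal L$ its Hodge metric. The anomaly equation \cite[(1.2)]{EFM} then reads
\begin{equation}\label{eq:anomaly}
dd^c\log\tau_{BCOV}=-c_1(\mathcal L,\|\cdot\|).
\end{equation}

\begin{proposition}\label{prop:theta}
The divisor $\Theta=\sum\kappa_iD_i$ is numerically equivalent to $\mathcal L$. For an arc $g\colon\D\to\overline S$ with $g(\D^\times)\subset S$, the BCOV exponent along $g$ is $\ord_0g^*\Theta$.
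\end{proposition}

\begin{proof}
Choose a polydisc in $\overline S$ with algebraic coordinates $x_i$, in which the boundary is $x_1\cdots x_m=0$. Let $e$ be a frame of $\mathcal L$ on it. By \eqref{eq:anomaly}, the function $u=\log\tau_{BCOV}-\log\|e\|^2$ is pluriharmonic off the boundary. Hence
\[
u=\sum_{i\leq m}c_i\log|x_i|^2+\operatorname{Re}F,
\]
where the $c_i$ are real and $F$ is holomorphic off the boundary.

The monodromy is unipotent, so canonical extensions commute with pull-back to arcs. By \cite[Thm.~4.4]{EFM}, we have $\log\|e\|^2=O(\log\log|t|^{-1})$ along every arc. Restrict $u$ to a coordinate disc which is transversal to $D_i$ and misses the other boundary components. On this disc, $\operatorname{Re}F$ is a multiple of $\log|t|$ up to $O(\log\log|t|^{-1})$. It follows that $F$ has a removable singularity there, and that $c_i$ is the BCOV exponent of the disc.

Thus $c_i=\kappa_i$, and $F$ extends holomorphically to the polydisc. Restriction of $u$ to $g$ now gives the second claim. For the first one, the description of $u$ shows that $\|\cdot\|^2/\tau_{BCOV}$ extends to a smooth flat metric on $\mathcal L(-\Theta)$.
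\end{proof}

\subsection{Reduction to the Baily--Borel boundary}

\begin{proof}[Proof of Theorem \ref{thmD}]
By Proposition \ref{prop:theta}, condition (1) says that $\Theta$ is effective. Condition (2) says that $\gamma_*\Theta$ is effective.

Each $\det\mathcal F^{p,k}$ is nef, since its Hodge metric has semi-positive curvature and vanishing Lelong numbers \cite{Griffiths,Schmid}. The sum of these bundles is $\mathcal G$. Hence each of them has degree zero on every curve contracted by $\gamma$. In particular this holds for $\mathcal F^{n,n}$ and for $\mathcal L$.

By the hypothesis on the Kodaira--Spencer map, the curvature of $\mathcal F^{n,n}$ is positive at a general point of $S$. No contracted curve passes through such a point, so $\gamma$ is birational. By Proposition \ref{prop:theta}, the divisor $\Theta$ has degree zero on all contracted curves.

The negativity lemma \cite[Lemma 3.39]{KM} states that, for a proper birational morphism $\gamma$ of normal varieties, a $\Q$-Cartier divisor whose negative is $\gamma$-nef is effective if and only if its direct image is effective. Applied to $\Theta$, it proves the theorem.
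\end{proof}

\end{document}
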